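\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\cA{{\mathcal{A}}}
\newcommand\cG{{\mathcal{G}}}
\newcommand\cK{{\mathcal{K}}}
\newcommand\cT{{\mathcal{T}}}
\newcommand\fa{{\mathfrak{a}}}
\newcommand\fg{{\mathfrak{g}}}
\newcommand\fk{{\mathfrak{k}}}
\newcommand\fn{{\mathfrak{n}}}
\newcommand\fz{{\mathfrak{z}}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\End{\operatorname{End}}
\newcommand\supp{\operatorname{supp}}
\newcommand\vol{\operatorname{vol}}
\newcommand\Haar{\mu_{\mathrm{Haar}}}
\allowdisplaybreaks

\begin{document}
\title[Egorov's theorem and quantum limits in higher rank]{The Egorov theorem
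at the Ehrenfest time and the Haar component of quantum limits in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact irreducible locally symmetric space of rank at least two
associated with a split semisimple group that has a simple factor other than
$G_2$. We prove that every regular quantum limit of joint eigenfunctions on $X$
dominates a fixed positive multiple of the Haar measure. The same holds for
sections of homogeneous vector bundles, in particular for eigenspinors of the
Dirac operator. No Hecke operators are used. For $SL_n(\RR)$ the multiple is
independent of $n$ and of the lattice. For products of hyperbolic planes and
for division algebras of prime degree, it tends to $1$ exponentially fast with
the rank. The proof rests on an Egorov theorem that holds exactly at the
Ehrenfest time, where the limits of observables cease to commute.
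\end{abstract}
\maketitle

\section*{Introduction}
Egorov's theorem says that, at high energy and for a fixed time, quantum
observables evolve by the classical flow. Consequently the phase space limits
of eigenfunctions, called quantum limits, are invariant measures. Jakobson and
Strohmaier \cite{JS} proved the theorem for vector bundles and used it to study
eigenspinors and eigenforms. Kordyukov \cite{Ko} proved it for transverse Dirac
operators on foliated manifolds, and he lists quantum ergodicity among the open
problems of that theory \cite{Ko2}. Behind these works lies the question of
which invariant measures actually occur. For the Laplacian in negative
curvature, the quantum unique ergodicity conjecture \cite{RS} asserts that only
the Liouville measure does.

We study this question on a compact locally symmetric space
$X=\Gamma\backslash G/K$ of higher rank. It is the leaf space of the Riemannian
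foliation of $\Gamma\backslash G$ by $K$-orbits. The Casimir operators form a
commuting transversally elliptic system, and their transverse bicharacteristic
flows combine into the action of a maximal split torus $A$. Silberman and
Venkatesh \cite{SV} constructed $A$-invariant quantum limits on
$\Gamma\backslash G$ for sequences of joint eigenfunctions whose spectral
parameters stay away from the walls. They asked whether these limits always
equal the Haar measure. For Hecke eigenfunctions on quotients coming from
division algebras of prime degree, they proved that they do \cite{SV2}.

Without Hecke operators, the best result known to us is due to Anantharaman
and Silberman \cite{AS}. From an entropy bound they deduced that quantum limits
have a Haar component when $G=SL_3(\RR)$, with weight at least $1/4$. They
obtained a Haar component also for lattices of inner type in $SL_n(\RR)$, with
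weight at least $1/2$ when $n$ is prime. For general lattices their bound does
not suffice once $n\geq4$, because measures on closed orbits of large subgroups
can have more than half of the maximal entropy. We also mention the entropy
bounds \cite{An,AN} and the results on supports \cite{DJ,ADM,KM} in rank one,
and the weight $1/2$ obtained in \cite{RW} for abelian groups of toral
automorphisms.

Our main result (Theorem~\ref{t:main}) concerns any split semisimple group $G$
of rank at least two having a simple factor other than $G_2$, and any
irreducible cocompact lattice. Every regular quantum limit $\mu$ satisfies
\[
\mu\geq c\,\Haar ,
\]
where $c>0$ depends only on the root system. Hence the eigenfunctions carry, in
the limit, at least $c$ times the expected mass in every open set. This covers
all compact quotients of $SL_n(\RR)$, $Sp_{2n}(\RR)$, $SO(n,n)$, $SO(n+1,n)$
of higher rank and of the split groups $E_6,E_7,E_8,F_4$. It applies to
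eigenspinors as well as to functions.

For $SL_n(\RR)$ the constant can be chosen independent of $n$. In two classical
families it exceeds $1/2$ and approaches $1$ (Theorem~\ref{t:rank}). One can
take
\[
c=1-2^{-r}\qquad\text{and}\qquad c=1-\binom{n}{\lfloor n/2\rfloor}^{-1},
\]
respectively, for irreducible quotients of a product of $r$ hyperbolic planes
and for division algebras of prime degree $n$. In these cases quantum unique
ergodicity holds up to an error that is exponentially small in the rank.

In higher rank the Ehrenfest times form the boundary of a polytope in the Lie
algebra of $A$. We compute the limit of an observable at any point of this
boundary (Theorem~\ref{t:egorov}). It is a function of certain position
operators in the Schr\"odinger representation. Opposite faces of the polytope
give canonically conjugate operators, and this yields an exclusion principle
(Theorem~\ref{t:excl}): a root cannot have trivial leafwise measures on both
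faces. Measure rigidity \cite{EK03,EK05,Li} then reduces the problem to
combinatorics of root systems.

The idea that localization at one time forces spreading one Ehrenfest time
later goes back to \cite{FN,An,AN}. It is combined with measure rigidity in
\cite{AS}, and applied to the fastest direction alone in \cite{ADM}. Localized
vectors in automorphic representations are used systematically in
\cite{SV,NV}. What is new here is the exact limit at the Ehrenfest time, and
the joint information that it gives on ergodic components at several such
times. We do not prove that $c=1$. Non-split groups, the group $G_2$, singular
spectral parameters and noncompact quotients are not treated.

\section{Joint eigensections and principal series}\label{s:setting}
In what follows $G$ is a connected semisimple Lie group with finite center
$Z_G$. Its Lie algebra $\fg$ is split over $\RR$ and has rank $r\geq2$. Fix an
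Iwasawa decomposition $G=KAN$, with Lie algebras $\fk,\fa,\fn$. The centralizer
$M$ of $A$ in $K$ is finite. Let $\Sigma$ be the root system, let $E_\alpha$ be
a nonzero root vector for $\alpha\in\Sigma$, and put
$U_\alpha=\exp\RR E_\alpha$. Elements of $\fa^*$ are extended to $\fg$ by zero
on the root spaces.

Let $\Gamma\subset G$ be a torsion-free irreducible cocompact lattice. Put
\[
X=\Gamma\backslash G/K,\qquad Y=\Gamma Z_G\backslash G,
\]
and denote by $\Haar$ the $G$-invariant probability measure on $Y$. For a
function $\varphi$ on $Y$ and $g\in G$, write $\varphi^g(y)=\varphi(yg)$.
Elements of $\fg$ act on functions as left invariant vector fields.

A finite dimensional unitary representation $V$ of $K$ defines a Hermitian
bundle on $X$, with space of sections $(L^2(\Gamma\backslash G)\otimes V)^K$.
A \emph{joint eigensection} is an element of $(\pi\otimes V)^K$, where
$\pi\subset L^2(\Gamma\backslash G)$ is an irreducible subrepresentation. Such
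sections span the whole space.

\begin{ex}
For trivial $V$, these are the joint eigenfunctions of the invariant
differential operators. If $X$ is spin, then, after passing to a double cover
of $G$ if necessary, the spinor bundle is of the above form. The Dirac operator
preserves each of the finite dimensional spaces $(\pi\otimes V)^K$. So it has
an orthonormal eigenbasis of joint eigensections.
\end{ex}

\begin{defn}
A sequence $u_j\in(\pi_j\otimes V)^K$ with $\|u_j\|=1$ is \emph{regular} if the
following conditions hold. Each $\pi_j$ is isomorphic to a unitary principal
series $\operatorname{Ind}_{MAN}^G(\sigma_j\otimes e^{i\lambda_j})$ with
$\sigma_j$ irreducible and $\lambda_j\in\fa^*$. Moreover
$\|\lambda_j\|\to\infty$, and no limit point of $\lambda_j/\|\lambda_j\|$ is
orthogonal to a root.
\end{defn}

This is the nondegeneracy condition of \cite{SV,AS}. The first requirement is
automatic when the imaginary part of the infinitesimal character is regular
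\cite[Theorem 16.10]{Kn}.

We pass to subsequences freely and drop the index $j$. Thus $\sigma$ is fixed,
$h=\|\lambda\|^{-1}\to0$, and $\xi_h=h\lambda\to\xi$, where
\begin{equation}\label{e:reg}
c_\alpha:=\xi([E_\alpha,E_{-\alpha}])\neq0,\qquad\alpha\in\Sigma .
\end{equation}
All the representations $\pi$ are realized in one Hilbert space $\cK$. It
consists of the square integrable functions $F:K\to V_\sigma$ with
$F(km)=\sigma(m)^{-1}F(k)$ for $m\in M$. These are sections of a flat bundle
over $K/M=G/MAN$, and $K$ acts on them by left translations. For $Z\in\fg$ we
have
\begin{equation}\label{e:dpi}
d\pi(Z)=L_Z+ih^{-1}\ell_Z,\qquad \ell_Z(kM)=\xi_h(\Ad(k^{-1})Z).
\end{equation}
Here $L_Z$ is the Lie derivative on half-densities along the vector field $v_Z$
on $G/MAN$ generated by $-Z$. It does not depend on $h$.

Let $o=eM$. The following properties are immediate from \eqref{e:reg} and
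\eqref{e:dpi}.
\begin{enumerate}
\item[(a)] For $Z\in\fk$ we have $\ell_Z=0$, and the vectors $v_Z(o)$ span
$T_o(K/M)$.
\item[(b)] For every root $\alpha$ we have $\ell_{E_\alpha}(o)=0$. For
$Z\in\fn$ we have $v_Z(o)=0$. The map $Z\mapsto d\ell_Z(o)$ is an isomorphism
of $\fn$ onto $T^*_o(K/M)$, whose inverse stays bounded as $h\to0$.
\item[(c)] For $H\in\fa$ we have $v_H(o)=0$, $\ell_H(o)=\xi_h(H)$ and
$d\ell_H(o)=0$.
\end{enumerate}

\section{The microlocal lift}
This section recalls the construction of \cite{SV} in the form needed below.
For $\varphi\in C(Y)$, let $T_\varphi$ be the compression to $\pi$ of
multiplication by $\varphi$, regarded as an operator in $\cK$. Then
$\|T_\varphi\|\leq\|\varphi\|_\infty$ and
\begin{equation}\label{e:cov}
\pi(g)T_\varphi\pi(g)^{-1}=T_{\varphi^g},\qquad
[d\pi(Z),T_\varphi]=T_{Z\varphi},
\end{equation}
the second identity holding for smooth $\varphi$. Along a subsequence,
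$T_\varphi$ converges weakly to an operator $\cT_\varphi$ for every
$\varphi\in C(Y)$.

\begin{lem}\label{l:lift}
There is a positive $\End(V_\sigma)$-valued measure $\boldsymbol\mu$ on $Y$, of
total mass the identity, such that
\[
(\cT_\varphi F)(k)=\boldsymbol\mu(\varphi^{k^{-1}})F(k).
\]
If $\varphi$ is $M$-invariant, then $\boldsymbol\mu(\varphi)$ is a scalar. If
$\varphi\in C(X)$, this scalar equals $\lim\int_X\varphi|u_j|^2$.
\end{lem}

\begin{proof}
Multiply the second identity in \eqref{e:cov} by $h$ and let $h\to0$. We find
that $\cT_\varphi$ commutes with the functions
$kM\mapsto\xi(\Ad(k^{-1})Z)$. Since $\xi$ is regular, they separate the points
of $K/M$. So $\cT_\varphi$ is multiplication by a bounded function
$b_\varphi:K\to\End(V_\sigma)$ with
$b_\varphi(km)=\sigma(m)^{-1}b_\varphi(k)\sigma(m)$.

By \eqref{e:cov}, $b_{\varphi^{k_0}}(k)=b_\varphi(k_0^{-1}k)$. Hence
$b_\varphi$ has a continuous representative, and we put
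$\boldsymbol\mu(\varphi)=b_\varphi(e)$. The second assertion is Schur's lemma.
The third follows because all the $u_j$ lie in the fixed finite dimensional
space $(\cK\otimes V)^K$.
\end{proof}

\begin{defn}
A \emph{quantum limit} of the sequence is a probability measure
$\mu=\langle\boldsymbol\mu\,v,v\rangle$ on $Y$, where $v\in V_\sigma$ is a unit
vector and $\boldsymbol\mu$ is obtained as above from a subsequence.
\end{defn}

The image of $\mu$ in $Y/M$ does not depend on $v$, and its image in $X$ is the
weak limit of $|u_j|^2\,d\vol$. From now on $v$ and $\mu$ are fixed.

\section{Wave packets and commutators}
Let $d=\dim K/M$. Choose coordinates $x\in\RR^d$ on $K/M$ centered at $o$, and
trivialize the flat bundle near $o$. For $f\in C_c^\infty(\RR^d)$ and small
$s>0$, let $J_sf\in\cK$ be the half-density
$s^{-d/2}f(x/s)\,v\,|dx|^{1/2}$. Put
\[
B_s^\varphi(f,f')=\langle T_\varphi J_sf,J_sf'\rangle .
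\]
Below, $O(\cdot)$ refers to the norm of $\cK$, and constants may depend on $f$
and $f'$.

\begin{lem}\label{l:comm}
Let $Q$ be a differential operator on $\RR^d$ with polynomial coefficients. For
$h^{1/2}\leq s\leq s_0$, with $s_0$ small, and for $\varphi\in C^\infty(Y)$,
\[
|B^\varphi_s(Qf,f')-B^\varphi_s(f,Q^*f')|\leq Cs\,\|\varphi\|_{C^1}.
\]
The constant is uniform when $Q$ ranges over a bounded subset of a finite
dimensional space.
\end{lem}

\begin{proof}
By (a), (b) and Taylor's formula, there are $Z_i\in\fk$ and bounded
$Z_i'\in\fn$ such that
\[
J_s\partial_if=s\,d\pi(Z_i)J_sf+O(s),\qquad
J_s(ix_if)=hs^{-1}d\pi(Z_i')J_sf+O(s+h/s).
\]
Note that $h/s\leq s$. The operators $d\pi(Z)$ are skew-symmetric, so
\eqref{e:cov} gives the estimate for $Q=\partial_i$ and $Q=ix_i$. For a
monomial in these operators, move the factors to the other side one at a time.
\end{proof}

\begin{lem}\label{l:ident}
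If $\|f\|=1$ and $\varphi\in C^\infty(Y)$, then
$B^\varphi_{h^{1/2}}(f,f)\to\mu(\varphi)$.
\end{lem}

\begin{proof}
We have $s\partial_sJ_sf=-J_sQf$, where $Q=x\cdot\partial+d/2=-Q^*$. By
Lemma~\ref{l:comm}, $|\partial_sB_s^\varphi(f,f)|\leq C$. Therefore
$|B^\varphi_{h^{1/2}}(f,f)-B^\varphi_s(f,f)|\leq Cs$. For fixed $s$,
Lemma~\ref{l:lift} gives $\lim_{h\to0}B_s^\varphi(f,f)=\mu(\varphi)+O(s)$. It
remains to let $s\to0$.
\end{proof}

Now take $s=h^{1/2}$, and write $J$ and $B^\varphi$ for $J_s$ and
$B_s^\varphi$. By (b), (c) and Taylor's formula,
\begin{equation}\label{e:contr}
\begin{aligned}
h^{1/2}d\pi(E_\alpha)Jf&=JW_{\alpha,h}f+O(h^{1/2}),\\
(d\pi(H)-i\lambda(H))Jf&=JS_{H,h}f+O(h^{1/2}),\qquad H\in\fa .
\end{aligned}
\end{equation}
Here $W_{\alpha,h}$ is a real linear combination of the $\partial_i$ and the
$ix_i$. The operator $S_{H,h}$ is the sum of the Lie derivative on
half-densities along a linear vector field and $i$ times a real quadratic form.

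The coefficients of these operators converge as $h\to0$. Denote the limits by
$W_\alpha$ and $S_H$. They generate unitary groups that preserve
$C_c^\infty(\RR^d)$. Passing to the limit in the commutation relations of
$\fg$, we obtain
\begin{equation}\label{e:ccr}
[W_\alpha,W_\beta]=ic_\alpha\delta_{\alpha,-\beta},\qquad
[S_H,W_\alpha]=\alpha(H)W_\alpha .
\end{equation}
By \eqref{e:reg}, the $2d$ operators $W_\alpha$ form a basis of the real span
of the $\partial_i$ and $ix_i$. Thus they generate the Schr\"odinger
representation in $L^2(\RR^d)$. Define self-adjoint operators
\[
q_\alpha=(ic_\alpha)^{-1}W_{-\alpha}.
\]
Then $[W_\beta,q_\alpha]=\delta_{\alpha\beta}$. The operators $q_\alpha$ and
$q_\beta$ commute unless $\beta=-\alpha$, while $q_\alpha$ and $q_{-\alpha}$
are canonically conjugate up to a nonzero factor.

Finally, let $\Psi_hf\in L^2(\Gamma\backslash G)$ be the vector of $\pi$ that
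corresponds to $Jf$. We extend $\Psi_h$ to $L^2(\RR^d)$ by first restricting
$f$ to the rescaled coordinate chart. Then $\|\Psi_h\|\leq1$ and
$\|\Psi_hf\|\to\|f\|$.

\section{Egorov's theorem}
Equip $\fa$ with the norm $|a|=\max_{\alpha\in\Sigma}\alpha(a)$. For a unit
vector $a$, put
\[
\Sigma_a=\{\alpha\in\Sigma:\alpha(a)=1\},\qquad
\fz_a=\bigoplus_{\alpha\in\Sigma_a}\RR E_\alpha,\qquad
a_h=\exp\bigl(\tfrac12(\log h)\,a\bigr).
\]
The element $a_h$ is the Ehrenfest time in the direction $a$. The Lie algebra
$\fz_a$ is abelian, and we write its elements as $z=\sum z_\alpha E_\alpha$.
The operators $q_\alpha$, $\alpha\in\Sigma_a$, commute. We regard them as one
$\fz_a$-valued operator $q^a$. By the Stone--von Neumann theorem, its spectral
measure $\rho^a_f$ in any vector $f$ is absolutely continuous.

\begin{thm}\label{t:egorov}
The measure $\mu$ is $A$-invariant. For every unit vector $a\in\fa$, every
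$\varphi\in C(Y)$ and all $f,f'\in L^2(\RR^d)$,
\[
\lim_{h\to0}\langle\varphi^{a_h}\Psi_hf,\Psi_hf'\rangle
=\langle m_\varphi(q^a)f,f'\rangle,\qquad
m_\varphi(z)=\int_Y\varphi(y\exp z)\,d\mu(y).
\]
\end{thm}

\begin{proof}
Every subsequence has a further subsequence along which
$\Psi_h^*\varphi^{a_h}\Psi_h$ converges weakly for all $\varphi\in C(Y)$. Call
the limit $\cA_\varphi$. The map $\varphi\mapsto\cA_\varphi$ is linear and
positive, and $\cA_1=1$. It suffices to identify it.

For smooth $\varphi$ we have
\[
h^{1/2}E_\alpha(\varphi^{a_h})=h^{(1-\alpha(a))/2}(E_\alpha\varphi)^{a_h},
\qquad H(\varphi^{a_h})=(H\varphi)^{a_h}.
\]
Together with \eqref{e:cov} and \eqref{e:contr}, this gives the following
identities of forms on $C_c^\infty(\RR^d)$:
\[
[W_\alpha,\cA_\varphi]=
\begin{cases}\cA_{E_\alpha\varphi},&\alpha\in\Sigma_a,\\
0,&\alpha\notin\Sigma_a,\end{cases}
\qquad [S_H,\cA_\varphi]=\cA_{H\varphi}.
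\]
They can be integrated, since the unitary groups preserve
$C_c^\infty(\RR^d)$.

In particular, $\cA_\varphi$ commutes with $e^{tW_\beta}$ for all
$\beta\notin\Sigma_a$. These include both members of each pair $\pm\beta$ that
does not meet $\Sigma_a$, and the groups generated by the components of $q^a$.
By the Stone--von Neumann theorem, $\cA_\varphi=m'_\varphi(q^a)$ for some
$m'_\varphi\in L^\infty(\fz_a)$.

The remaining identities give
\[
m'_{\varphi^{\exp z_0}}(z)=m'_\varphi(z+z_0),\qquad
m'_{\varphi^{\exp H}}(z)=m'_\varphi(e^{-\operatorname{ad}H}z).
\]
By the first, $m'_\varphi$ is continuous, and
$m'_\varphi(z)=\int\varphi(y\exp z)\,d\mu'(y)$, where $\mu'$ is the probability
measure $\varphi\mapsto m'_\varphi(0)$. By the second, $\mu'$ is $A$-invariant.

It remains to show that $\mu'=\mu$. Fix $\varphi\in C^\infty(Y)$ and
$f\in C_c^\infty(\RR^d)$ with $\|f\|=1$. For $t\geq0$ put
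$\varphi_t=\varphi^{\exp(-ta)}$ and $\phi_h(t)=B^{\varphi_t}(f,f)$. Since
$|a|=1$, we have $\|\varphi_t\|_{C^1}\leq Ce^t$. By \eqref{e:cov} and
\eqref{e:contr},
\[
\phi_h'(t)=B^{\varphi_t}(S_{a,h}f,f)+B^{\varphi_t}(f,S_{a,h}f)+O(h^{1/2}).
\]
The operator $S_{a,h}$ is skew-symmetric, so Lemma~\ref{l:comm} gives
$|\phi_h'(t)|\leq Ch^{1/2}e^t$. Therefore, for fixed $\tau>0$ and small $h$,
\[
|\phi_h(\tfrac12|\log h|-\tau)-\phi_h(0)|\leq Ce^{-\tau},
\]
with $C$ independent of $\tau$ and $h$.

Let $h\to0$. By Lemma~\ref{l:ident}, $\phi_h(0)\to\mu(\varphi)$. The other term
tends to
\[
\langle\cA_{\varphi^{\exp(\tau a)}}f,f\rangle
=\int m'_\varphi(e^{-\tau}z)\,d\rho^a_f(z),
\]
and this tends to $\mu'(\varphi)$ as $\tau\to\infty$. Hence $\mu'=\mu$.
\end{proof}

\section{Preliminaries on leafwise measures}
In this section $\mu$ may be any $A$-invariant probability measure on $Y$. Let
$U$ be a connected unipotent subgroup that is normalized by $A$ and contracted
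by some element of $A$. The leafwise measures $\mu_y^U$ are Radon measures on
$U$, defined up to a factor for almost every $y$. Put
\[
R(y)=\{\alpha\in\Sigma:\ \mu_y^{U_\alpha}\text{ is not supported at the
identity}\}.
\]
We use the following known facts. For the first three, see
\cite[Sections 6--9]{EL} and \cite{EK03,EK05}.
\begin{enumerate}
\item[(L1)] There is a conull set on which $e\in\supp\mu_y^U$, and such that
$\supp\mu_y^U=u\supp\mu^U_{yu}$ whenever $u\in U$ and both $y$ and $yu$ belong
to it. The leafwise measures are $A$-equivariant. They agree almost everywhere
with those of the $A$-ergodic components. In particular, $R$ is $A$-invariant.
\item[(L2)] Let $H\in\fa$ be regular and $U=\prod_{\alpha(H)>0}U_\alpha$. For a
suitable order of the factors, $\mu_y^U$ is almost surely proportional to the
image of the product of the measures $\mu_y^{U_\alpha}$.
\item[(L3)] If $\mu$ is ergodic, there are numbers $s_\alpha\geq0$, positive
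exactly for $\alpha\in R$, such that the entropy of $\exp H$ equals
$\sum_\alpha s_\alpha\max(\alpha(H),0)$ for all $H\in\fa$.
\item[(L4)] If $\mu$ is ergodic, $\alpha,\beta\in R$ and
$\alpha+\beta\in\Sigma$, then $\mu$ is invariant under $U_{\alpha+\beta}$
\cite{EK03,EK05}.
\item[(L5)] If $\mu$ is ergodic and $R$ contains a root of a simple ideal
isomorphic to $\mathfrak{sl}_2(\RR)$, then $\mu$ is invariant under the
corresponding factor of $G$. This is \cite[Theorem 1.1]{Li}. Its entropy
hypothesis follows from (L3) and ergodicity. Its recurrence hypothesis follows
from Poincar\'e recurrence for the part of $A$ in the other factors.
\end{enumerate}

A set $R\subset\Sigma$ is \emph{closed} if $(R+R)\cap\Sigma\subset R$. We call
it a \emph{subsystem} if it is closed and $R=-R$. The next lemma is a standard
consequence of the facts above.

\begin{lem}\label{l:R}
For almost every $y$, the set $R(y)$ is a subsystem. If it contains an
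irreducible component of $\Sigma$, then the ergodic component of $y$ is
$\Haar$.
\end{lem}

\begin{proof}
We may assume that $\mu$ is ergodic. By (L4), $R$ is closed. A transformation
and its inverse have the same entropy, so (L3) gives
$\sum_{\gamma\in R}s_\gamma\gamma=0$.

Let $R_u=R\setminus(-R)$, and let $\delta$ be the sum of its elements. Since
$R$ is closed, $(R_u+R)\cap\Sigma\subset R_u$. Take $\gamma\in R$. By
considering root strings, we see that the reflection in $\gamma$ maps
$\{\beta\in R_u:\langle\beta,\gamma\rangle<0\}$ into $R_u$. Hence
$\langle\delta,\gamma\rangle\geq0$. The inequality is strict if
$\gamma\in R_u$, because $\gamma$ itself is not in the image. Pairing the
relation $\sum s_\gamma\gamma=0$ with $\delta$, we get $R_u=\emptyset$.

In an irreducible root system of rank at least two, every root is a sum of two
roots. So if $R$ contains an irreducible component of $\Sigma$, then $\mu$ is
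invariant under a simple factor $G_1$ of $G$, by (L4) or (L5). As $\Gamma$ is
irreducible, $\Gamma G_1$ is dense in $G$, and $\mu=\Haar$.
\end{proof}

\begin{lem}\label{l:conull}
For every unit vector $a\in\fa$ there is a conull set $Y_a$ with the
following property. If $y\in Y_a$, $z\in\fz_a$ and $y\exp z\in Y_a$, then
$R(y\exp z)=R(y)$, and $z_\alpha=0$ for all $\alpha\in\Sigma_a\setminus R(y)$.
\end{lem}

\begin{proof}
The orbits of $y$ and $y\exp z$ under $\exp(ta)$ are asymptotic as
$t\to+\infty$. So Birkhoff limits of continuous functions agree at these two
points. The indicator function of a level set of $R$ is invariant, and hence is
an almost everywhere limit of such Birkhoff limits. This proves the first
assertion.

For the second, take a regular $H$ close to $a$ and let $U$ be as in (L2). Then
$\exp z\in U$, and $\exp z\in\supp\mu_y^U$ by (L1). Since $\fz_a$ is abelian,
$\exp z=\prod\exp(z_\alpha E_\alpha)$ in any order. Now apply (L2).
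\end{proof}

\section{An exclusion principle}
We return to the quantum limit $\mu$.

\begin{thm}\label{t:excl}
Let $\Omega\subset\fa$ be a finite set of unit vectors. There are random
subsystems $R_a$, $a\in\Omega$, defined on one probability space, such that
\begin{enumerate}
\item each $R_a$ has the distribution of $R(y)$ under $\mu$;
\item almost surely, $\alpha\in R_a\cup R_b$ whenever $a,b\in\Omega$,
$\alpha(a)=1$ and $\alpha(b)=-1$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix a unit vector $f_0\in L^2(\RR^d)$. Push the measure $|\Psi_hf_0|^2\,dy$
forward to $Y^\Omega$ by the map $y\mapsto(ya_h)_{a\in\Omega}$. Let $\PP$ be a
weak limit of these measures, and denote the coordinates on $Y^\Omega$ by
$p_a$. By Theorem~\ref{t:egorov}, $p_a$ is distributed as $y\exp z$, where $y$
and $z$ are independent with laws $\mu$ and $\rho^a_{f_0}$.

Shrink $Y_a$ so that its intersection with each level set of $R$ is
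$\sigma$-compact. By Lemma~\ref{l:conull}, the formula $R_a(y\exp z)=R(y)$, for
$y\in Y_a$ and $z\in\fz_a$, defines a Borel function on $Y_a\exp\fz_a$. The
random variables $R_a=R_a(p_a)$ satisfy (1).

Let $\alpha(a)=1$ and $\alpha(b)=-1$. Let $s_a$ be the indicator function of
the set of points of $Y_a\exp\fz_a$ at which $\alpha\notin R_a$. Define a
function $e_a$, vanishing outside this set, by
\[
e_a(y\exp z)=s_a(y\exp z)\,e^{iz_\alpha},\qquad y\in Y_a,\ z\in\fz_a .
\]
By Lemma~\ref{l:conull}, it is a well-defined Borel function.

Let $\kappa_a$ be the image of the product of $\mu$ and a Gaussian measure on
$\fz_a$ under the map $(y,z)\mapsto y\exp z$. Choose continuous functions
$e_{a,k}$ and $s_{a,k}$, bounded by $1$, that converge to $e_a$ and $s_a$
almost everywhere with respect to $\kappa_a$. For $f\in L^2(\RR^d)$, we expand
the square and use Theorem~\ref{t:egorov} to get
\begin{multline*}
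\lim_{h\to0}\|e_{a,k}^{a_h}\Psi_hf-s_{a,k}^{a_h}\Psi_he^{iq_\alpha}f\|^2\\
=\iint|e_{a,k}(y\exp z)-s_{a,k}(y\exp z)e^{iz_\alpha}|^2\,
d\mu(y)\,d\rho_f^a(z).
\end{multline*}
Since $\rho^a_f$ is absolutely continuous, the right hand side tends to $0$ as
$k\to\infty$.

Write $w\approx w'$ if $\lim_{k}\limsup_{h}\|w-w'\|=0$. Let $\hat e_a$ and
$\hat s_a$ denote multiplication by $e_{a,k}^{a_h}$ and $s_{a,k}^{a_h}$. We
have shown that
\[
\hat e_a\Psi_hf\approx\hat s_a\Psi_hPf,\qquad P=e^{iq_\alpha}.
\]
By \eqref{e:ccr}, there is $t\in\RR$ such that $P'=e^{itq_{-\alpha}}$
anticommutes with $P$. Repeat the construction with $b$, $-\alpha$ and
$e^{itz_{-\alpha}}$ in place of $a$, $\alpha$ and $e^{iz_\alpha}$. This gives
\[
\hat e_b\Psi_hf\approx\hat s_b\Psi_hP'f .
\]
The four multiplication operators commute and have norm at most $1$. Therefore
\[
\hat s_a\hat s_b\Psi_hPP'f\approx\hat e_a\hat e_b\Psi_hf
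\approx\hat s_a\hat s_b\Psi_hP'Pf=-\hat s_a\hat s_b\Psi_hPP'f .
\]
Taking $f=(PP')^{-1}f_0$, we obtain $\hat s_a\hat s_b\Psi_hf_0\approx0$. This
means that
\[
\lim_{k\to\infty}\int|s_{a,k}(p_a)\,s_{b,k}(p_b)|^2\,d\PP=0 .
\]
The laws of $p_a$ and $p_b$ are absolutely continuous with respect to
$\kappa_a$ and $\kappa_b$. Hence $s_a(p_a)s_b(p_b)=0$ almost surely, that is,
$\alpha\in R_a$ or $-\alpha\in R_b$. Since $R_b=-R_b$, this proves (2).
\end{proof}

Apply the theorem to $\Omega=\{a,-a\}$. If $S\subset\Sigma_a$ and $R_a$ misses
$S$, then $R_{-a}$ contains $S$. So the random subsystem $R=R(y)$ satisfies
\begin{equation}\label{e:force}
\PP(R\cap S=\emptyset)\leq\PP(S\subset R)\qquad
\text{whenever }|a|=1\text{ and }S\subset\Sigma_a .
\end{equation}

\section{Random subsystems of a root system}
We now show that \eqref{e:force} forces $R$ to be the whole root system with
definite probability.

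\begin{proposition}\label{p:roots}
Let $\Sigma$ be a reduced irreducible root system other than $G_2$. There is
$c(\Sigma)>0$ such that every random subsystem $R$ satisfying \eqref{e:force}
has
\[
w:=\PP(R=\Sigma)\geq c(\Sigma).
\]
For $A_{n-1}$ one can take $c(\Sigma)=2^{1-n}$.
\end{proposition}

\begin{proof}
Call an event \emph{small} if its probability is at most $Cw$, with $C$
depending only on $\Sigma$. We use the standard coordinates for root systems,
and the list of maximal proper subsystems of Borel and de Siebenthal
\cite{BdS}. We begin with two consequences of \eqref{e:force}.

First, taking $S=\{\alpha\}$, we get
\begin{equation}\label{e:half}
\PP(\alpha\in R)\geq1/2
\end{equation}
for every root that lies in some $\Sigma_a$. This includes all long roots, for
which we can take $a=\alpha^\vee/2$.

Second, call a unit vector $a$ \emph{minuscule} if all roots take the values
$0,\pm1$ on it, and put $\Sigma^0_a=\{\alpha:\alpha(a)=0\}$. In this case the
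only subsystem containing $\Sigma_a$ is $\Sigma$. Indeed, $\fz_a$ and
$\fz_{-a}$ generate an ideal of the simple Lie algebra. Hence
\begin{equation}\label{e:levi}
\PP(R\subset\Sigma^0_a)\leq w\qquad\text{for minuscule }a .
\end{equation}

\emph{Type $A_{n-1}$.} There are $2^{n-1}-1$ maximal proper subsystems, and all
have the form $\Sigma_a^0$ with $a$ minuscule. So $1\leq2^{n-1}w$.

\emph{Types $C_n$ and $D_n$.} The maximal subsystems of type $A_{n-1}$ have the
form $\Sigma^0_a$ with $a$ minuscule. For any other maximal subsystem $R_0$,
there is a partition of $\{1,\dots,n\}$ into nonempty sets $I$ and $I'$ such
that $R_0$ misses
\[
S=\{e_i+e_j:\ i\in I,\ j\in I'\}.
\]
The set $S$ lies in $\Sigma_a$ for $a=(\frac12,\dots,\frac12)$. It generates
the maximal subsystem $\Sigma^0_{a'}$, where $a'$ is the minuscule vector equal
to $\frac12$ on $I$ and $-\frac12$ on $I'$. By \eqref{e:force} and
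\eqref{e:levi}, $\PP(R\subset R_0)\leq2w$. So the whole probability space is
small.

\emph{Type $B_n$.} Put $I(R)=\{i:e_i\in R\}$. Let $I$ be a proper subset of
$\{1,\dots,n\}$ and let $j\notin I$. The set
\[
S=\{e_j\}\cup\{e_j-e_i:\ i\in I\}
\]
lies in $\Sigma_{e_j}$. If $I(R)=I$, then $R$ misses $S$. If $S\subset R$, then
$I(R)\supset I\cup\{j\}$. Thus
\[
\PP(I(R)=I)\leq\PP(I(R)\supsetneq I).
\]
If $I(R)=\{1,\dots,n\}$, then $R=\Sigma$. By downward induction, every event
$I(R)=I$ is small.

\emph{Types $E_6$ and $E_7$.} By \eqref{e:half}, the mean of $|R|$ is at least
$36$ and $63$, respectively. The maximal subsystems $D_5\subset E_6$ and
$E_6\subset E_7$ have the form $\Sigma^0_a$ with $a$ minuscule. The others are
$A_5+A_1$ and $3A_2$ in $E_6$, and $D_6+A_1$, $A_7$ and $A_5+A_2$ in $E_7$. So
outside a small event $|R|\leq32$ and $|R|\leq62$, respectively. This bounds
$w$ from below.

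\emph{Type $F_4$.} The short root $e_1$ lies in $\Sigma_{e_1}$, so
\eqref{e:half} holds for all roots. Give weight $1$ to long roots and weight
$4$ to short roots. Then $\Sigma$ has weight $120$, and the mean weight of $R$
is at least $60$. The maximal subsystems $B_4$, $C_3+A_1$ and $2A_2$ have
weights $56$, $56$ and $30$. Hence $60\leq56+64w$.

\emph{Type $E_8$.} Condition \eqref{e:force} is preserved by averaging over the
Weyl group. So we may assume that the law of $R$ is invariant under it. There
are $120$ subsystems of type $E_7+A_1$, namely
\[
R_\beta=\{\alpha:\langle\alpha,\beta\rangle\in2\ZZ\},\qquad\beta\in\Sigma/\pm .
\]
They have $128$ roots. The other maximal subsystems, $D_8$, $A_8$, $E_6+A_2$
and $2A_4$, have at most $112$. Let $p$ be the probability that $R$ lies in
some $R_\beta$. By \eqref{e:half}, $120\leq112+16p+128w$, that is,
$p\geq\frac12-8w$.

Take $S=\{e_1\pm e_j:2\leq j\leq7\}\subset\Sigma_{e_1}$. Both $R_{e_1+e_8}$ and
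$R_{e_1-e_8}$ miss $S$. If $R$ lies in some $R_\beta$, choose one such
$R_\beta$ uniformly at random. Each of the $120$ is then chosen with
probability $p/120$. Therefore $\PP(R\cap S=\emptyset)\geq p/60$.

On the other hand, $S$ generates the subsystem $D_7$ on $e_1,\dots,e_7$. The
only proper subsystems containing it are itself and the standard $D_8$. They
have $1080$ and $135$ conjugates, so $\PP(S\subset R)\leq w+1/135$. Now
\eqref{e:force} gives
\[
\frac1{120}-\frac{2w}{15}\leq w+\frac1{135},
\]
which bounds $w$ from below.
\end{proof}

\section{The Haar component}
We can now state and prove the main theorem.

\begin{thm}\label{t:main}
Let $G$ be a connected semisimple Lie group with finite center. Suppose that
its Lie algebra is split, has rank at least two, and has a simple ideal not of
type $G_2$. There is $c>0$, depending only on the root system of $G$, with the
following property. For every torsion-free irreducible cocompact lattice
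$\Gamma$, every $V$ and every regular sequence $u_j$ of joint eigensections,
each quantum limit $\mu$ satisfies
\[
\mu\geq c\,\Haar .
\]
In particular $\mu$ has full support, and for every open set $O\subset X$,
\[
\liminf_{j\to\infty}\int_O|u_j|^2\,d\vol\geq c\,\frac{\vol O}{\vol X}.
\]
\end{thm}

\begin{proof}
By Theorem~\ref{t:egorov}, $\mu$ is $A$-invariant. Let $\Sigma_1$ be an
irreducible component of $\Sigma$ other than $G_2$. We apply \eqref{e:force} to
vectors $a$ in the corresponding simple ideal. Then $R(y)\cap\Sigma_1$ is a
random subsystem of $\Sigma_1$ to which Proposition~\ref{p:roots} applies. So
$\Sigma_1\subset R(y)$ on a set of measure at least $c(\Sigma_1)$. By
Lemma~\ref{l:R}, the ergodic component of almost every point of this set is
$\Haar$. The last assertion follows from Lemma~\ref{l:lift}.
\end{proof}

\begin{rem}
The space $L^2(\Gamma\backslash G)$ entered the proof only through the relations
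\eqref{e:cov} and the commutativity of multiplication operators. So the theorem
remains true, with the same constant, if $u_j$ is twisted by a flat Hermitian
bundle that depends arbitrarily on $j$.
\end{rem}

\begin{rem}
The short roots of $G_2$ lie in the interior of the convex hull of the roots.
They belong to no $\Sigma_a$, and Theorem~\ref{t:excl} says nothing about them.
This is the reason for the exception in Theorem~\ref{t:main}.
\end{rem}

\section{Spaces of large rank}
So far we have used only two Ehrenfest times at once. Using exponentially many
of them gives much better constants.

\begin{thm}\label{t:rank}
In Theorem~\ref{t:main} one can choose $c$ as follows.
\begin{enumerate}
\item If $\fg=\mathfrak{sl}_2(\RR)^r$, then $c=1-2^{-r}$.
\item Let $G=SL_n(\RR)$ with $n$ an odd prime. Let $\Gamma$ be commensurable
with the group of norm one elements of an order in a central division algebra
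of degree $n$ over $\mathbb Q$. Then
$c=1-\binom n{\lfloor n/2\rfloor}^{-1}$.
\item If $G=SL_n(\RR)$ with $n\geq3$, and $\Gamma$ is arbitrary, then $c$ is an
absolute positive constant.
\end{enumerate}
\end{thm}

Part (3) needs a lemma on tournaments, that is, on orientations of a complete
graph. For a set $B$ of vertices of a tournament, let $\cG_B$ be the undirected
graph, on all the vertices, formed by the arcs going from $B$ to its
complement.

\begin{lem}\label{l:tour}
There are $c_0>0$ and $n_0$ such that, for every tournament on $n\geq n_0$
vertices, the graph $\cG_B$ is connected for at least $c_02^n$ sets $B$.
\end{lem}

\begin{proof}
Let $\delta(u)$ be the smaller of the in-degree and the out-degree of a vertex
$u$. At most $2m+1$ vertices have out-degree at most $m$, and likewise for
in-degrees. So at most $4m+2$ vertices have $\delta(u)\leq m$. In particular,
for $n>10$ there is a vertex $u_0$ with $\delta(u_0)\geq n/5$. Choose $B$
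uniformly at random.

Take $u\neq u_0$, and condition on which of $u$ and $u_0$ lie in $B$. Let
$N(u)$ be the set of out-neighbors of $u$ if $u\in B$, and the set of its
in-neighbors otherwise. Define $N(u_0)$ in the same way. Both sets have at
least $\frac25\delta(u)$ elements.

Any four vertices contain a transitive triple, that is, vertices $x,y,z$ with
$x\to y\to z$ and $x\to z$. So we can find at least $c_1\delta(u)-C$ pairs of
transitive triples, $(x,y,z)$ in $N(u)$ and $(x',y',z')$ in $N(u_0)$, which are
all disjoint and avoid $u$ and $u_0$. Here $c_1>0$ and $C$ are absolute.

Suppose that $x,x'\in B$ and $z,z'\notin B$. Then $y$ is connected to $u$ in
$\cG_B$, and $y'$ to $u_0$, whether or not $y$ and $y'$ lie in $B$. Suppose
also that the arc between $y$ and $y'$ goes from $B$ to its complement. Then
$u$ is connected to $u_0$. These events have probability $2^{-6}$ and are
independent for different pairs. So $u$ fails to be connected to $u_0$ with
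probability at most $Ce^{-c_2\delta(u)}$, with $c_2>0$ absolute.

Put $L=\{u:\delta(u)<k\}$, so that $|L|\leq4k$. For a suitable absolute $k$,
with probability at least $3/4$ all the vertices outside $L$ lie in the
component of $u_0$. For large $n$, the following also holds with probability at
least $3/4$. Every $u\in L$ with small in-degree has an out-neighbor outside
$B\cup L$, and every $u\in L$ with small out-degree has an in-neighbor in
$B\setminus L$.

Suppose that both events occur. Modify $B$ at the vertices outside the
component of $u_0$: put those with small in-degree into $B$, and the others
into its complement. The new graph is connected. The modification affects only
$L$, so it is at most $2^{4k}$-to-one. Thus we can take $c_0=2^{-4k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rank}]
Suppose that for any distinct $a,b\in\Omega$ there is a root with
$\alpha(a)=1$ and $\alpha(b)=-1$. By Theorem~\ref{t:excl}, at most one of the
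sets $R_a$ is empty. Hence
\begin{equation}\label{e:clique}
\mu\{y:R(y)=\emptyset\}\leq1/|\Omega| .
\end{equation}

(1) Let $\Omega$ consist of the $2^r$ vectors on which every root takes the
value $\pm1$. Then \eqref{e:clique} applies. By Lemma~\ref{l:R}, every ergodic
component with $R\neq\emptyset$ is $\Haar$.

(2) For a nonempty proper subset $B$ of $\{1,\dots,n\}$, let $a_B\in\fa$ be the
traceless part of its indicator vector. Then $(e_i-e_j)(a_B)=1$ exactly when
$i\in B$ and $j\notin B$. Let $\Omega$ consist of the $a_B$ with
$|B|=\lfloor n/2\rfloor$. For distinct sets $B$ and $B'$ of this size, take
$i\in B\setminus B'$ and $j\in B'\setminus B$. The root $e_i-e_j$ shows that
\eqref{e:clique} applies.

By (L3), an ergodic component with $R\neq\emptyset$ has positive entropy for
some element of $A$. For the lattices in question, the only $A$-invariant
ergodic probability measure with this property is $\Haar$. This is the form of
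the theorem of Einsiedler, Katok and Lindenstrauss \cite{EKL} used in
\cite{SV2,AS}.

(3) For $n<n_0$ use Proposition~\ref{p:roots}. For $n\geq n_0$, let $\Omega$
consist of all the vectors $a_B$, and write $R_B$ for $R_{a_B}$. Fix $i\neq j$.
By Theorem~\ref{t:excl}, almost surely at least one of the following holds:
\begin{itemize}
\item $\pm(e_i-e_j)\in R_B$ for all $B$ that contain $i$ but not $j$;
\item $\pm(e_i-e_j)\in R_B$ for all $B$ that contain $j$ but not $i$.
\end{itemize}
Orient the edge from $i$ to $j$ in the first case and from $j$ to $i$ in the
second, making a fixed choice if both hold. We obtain a random tournament such
that $R_B$ contains the roots of all the edges of $\cG_B$.

If $\cG_B$ is connected, then $R_B=\Sigma$. By Lemma~\ref{l:tour}, this happens
for at least $c_02^n$ sets $B$. Each $R_B$ is distributed as $R(y)$. Taking
expectations, we get $\mu\{R=\Sigma\}\geq c_0$, and Lemma~\ref{l:R} completes
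the proof.
\end{proof}

\begin{rem}
A quantized cat map has quantum limits that give mass $1/2$ to a fixed point
\cite{FND}. Tensor products of $r$ such states give mass $2^{-r}$ to a fixed
point of the product $\ZZ^r$-action. This is the value in \eqref{e:clique} for
$\mathfrak{sl}_2(\RR)^r$. It suggests that improving part (1) will require
information beyond the Ehrenfest time.
\end{rem}

\end{document}
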